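\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem*{Thm*}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}[Cor]{Proposition}
\newtheorem{Lem}[Cor]{Lemma}

\renewcommand\ge{\geqslant} \renewcommand\le{\leqslant}
\def\C{{\mathbb C}} \def\Z{{\mathbb Z}} \def\Q{{\mathbb Q}} \def\R{{\mathbb R}}
\def\A{{\mathbb A}} \def\PP{{\mathbb P}} \def\B{{\mathbb B}} \def\D{{\mathbb D}}
\def\cX{{\mathcal X}} \def\e{\varepsilon} \def\id{\operatorname{id}}

\begin{document}

\title{Zero estimates for orbits of \'etale maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Multiplicity estimates bound the contact between a hypersurface and a trajectory of a polynomial vector field by a power of the degree. We prove the counterpart in discrete time. A Zariski dense orbit of an \'etale endomorphism in dimension $n\ge2$ has $O(d^{2n-2}\log d)$ points on any hypersurface of degree $d$. This is a quantitative form of the dynamical Mordell--Lang theorem of Bell, Ghioca and Tucker, and for surfaces it is sharp up to the logarithm.

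  For polynomial automorphisms over $\Z$ the bound is effective and depends only on the dimension and the degrees. The proof replaces the given $p$-adic trajectory by an extremal one, and shows that near such a trajectory the first few iterates of the map control the whole flow.
\end{abstract}
\maketitle

\section{Introduction}

Let $X\subset\PP^N$ be a complex quasi-projective variety, let $f:X\to X$ be an \'etale endomorphism, and let $a\in X$. The basic example is a polynomial automorphism of $\C^n$. The \emph{return set} of a subvariety $V\subset\PP^N$ is
\begin{equation}
  R(V)=\{k\ge0 : f^k(a)\in V\}.
\end{equation}
One may regard $f$ as a non-linear system of recurrences. If $V=\{P=0\}$, then $R(V)$ is the set of zeros of $P$ evaluated on one solution.

A zero estimate for the orbit should answer the following question: \emph{if $V$ has degree $d$ and $R(V)$ is finite, how many elements can $R(V)$ have?} When the orbit is Zariski dense in a variety of dimension $n$, linear algebra produces hypersurfaces with at least $\binom{d+n}{n}-1$ returns. The problem is to find an upper bound of a similar shape.

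\subsection{Historical sketch}

For differential equations, the corresponding question concerns the multiplicity of a zero of $P$ on a non-singular trajectory. In transcendental number theory, Nesterenko~\cite{nes} obtained the optimal order $d^n$ by elimination theory. With applications to control theory in mind, Gabrielov~\cite{gab} obtained a bound of order $d^{2n}$ with much better constants, by studying all nearby trajectories at once. Binyamini~\cite{bin} refined Gabrielov's method and combined the advantages of the two results. For the number of zeros on a compact piece of a trajectory, polynomial bounds are proved in~\cite{bin2,bs} under hypotheses on the invariant varieties of the vector field.

Novikov and Yakovenko~\cite{ny} studied the discrete version of the multiplicity problem, which asks for the number of \emph{consecutive} returns. For dimension-preserving polynomial maps they obtained a bound given by a tower of exponentials.

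In arithmetic dynamics, the subject begins with the Skolem--Mahler--Lech theorem on linear recurrences. Bell~\cite{bell} extended Skolem's $p$-adic method to automorphisms of affine varieties. Bell, Ghioca and Tucker~\cite{bgt} then proved that $R(V)$ is a finite union of points and arithmetic progressions for every \'etale map. For general maps this statement is the dynamical Mordell--Lang conjecture; see~\cite{xie} for a survey.

\subsection{The known estimates}

The model for our results is the following theorem.

\begin{Thm*}[\cite{bin}]
  Let $P$ be a polynomial of degree $d\ge n-1$ on $\C^n$, and consider a trajectory through a non-singular point of a polynomial vector field of degree $\delta$. If the multiplicity of $P$ at this point along the trajectory is finite, then it is at most $2^{n+1}(d+(n-1)(\delta-1))^n$.
\end{Thm*}

The theorem of~\cite{bgt} has no such quantitative content. It rests on the finiteness of the zero set of a $p$-adic analytic function, and gives no control as $V$ varies.

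Bounds for $\#R(V)$ are available when the dynamics comes from an algebraic group. For a linear map, $P(f^k(a))$ is an exponential polynomial. Its $p$-adic zeros were counted by Robba~\cite{robba}, which gives the order $d^n$, and Schmidt~\cite{schmidt} gave a much larger bound depending only on the order of the recurrence. Ostafe and Sha~\cite{os} initiated the quantitative study of the dynamical Mordell--Lang problem and treated several classes of monomial maps. For instance, for a power map and a point with multiplicatively independent coordinates they obtain $(8m)^{4m^5}$, where $m$ is the number of monomials of $P$. We know of no previous polynomial bound for general \'etale maps, even for consecutive returns.

\subsection{Overview of this paper}

Our main result requires no hypothesis on the invariant subvarieties of $f$, and does not involve the height of $V$.

\begin{Thm}\label{thm:main}
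  Let $X,f,a$ be as above, and let $n\ge2$ be an upper bound for the dimension of the Zariski closure of the orbit. There exist $q,k_0,C$ with the following property. For every hypersurface $V\subset\PP^N$ of degree $d$, the set $R(V)$ is the union of some of the progressions $\{k\ge k_0: k\equiv i \bmod q\}$ and at most
  \begin{equation}
    C\,d^{2n-2}\log(2d)
  \end{equation}
  further integers.
\end{Thm}

For $n=2$, for instance for dense orbits of H\'enon maps, this matches the lower bound up to the logarithm. For $n\ge3$ the exponent lies between those of Nesterenko and Gabrielov, and we do not claim that it is optimal; see \S\ref{sec:remarks}.

\begin{Cor}\label{cor:sub}
  Suppose that the orbit is Zariski dense in an irreducible variety $Y$ of dimension $n\ge2$. There is a constant $C$ such that every $V\subset Y$ of pure dimension $m<n$ satisfies
  \begin{equation}
    \#R(V)\le C\,(\deg V)^{\frac{2n-2}{n-m}}\log(2\deg V).
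  \end{equation}
  In particular, in every dimension a curve of degree $d$ contains at most $Cd^2\log(2d)$ points of the orbit.
\end{Cor}

Like the estimates of Gabrielov and Binyamini, our bound has a form that is uniform in the coefficients and the initial point. Here and below, $C_n$ denotes an effectively computable constant depending only on $n$.

\begin{Thm}\label{thm:uniform}
  Let $n\ge2$, let $f$ be an automorphism of $\A^n_{\Z_p}$ of degree at most $\delta$, and let $a\in\Z_p^n$. There is an integer $1\le q\le p^{21n+9}$ with the following property. For every polynomial $P$ of degree at most $d$, on each residue class modulo $q$ the sequence $P(f^k(a))$, $k\in\Z$, either vanishes identically or has at most
  \begin{equation}
    C_n\,\delta^{3n^2q}\,d^{2n-2}\log(2d)
  \end{equation}
  zeros.
\end{Thm}

For automorphisms over $\Z$ one may take $p=2$, and the bound then depends only on $n,\delta,d$. This covers all integer recurrences $u_{k+n}=G(u_{k+1},\ldots,u_{k+n-1})\pm u_k$. We also obtain a zero estimate on cubes, in the spirit of those used on commutative algebraic groups.

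\begin{Cor}\label{cor:cube}
  Let $f_1,\ldots,f_m$ be commuting automorphisms as in Theorem~\ref{thm:uniform}. There is an effective constant $C=C(n,p,\delta)$ with the following property. If a polynomial of degree at most $d$ vanishes at $f_1^{k_1}\cdots f_m^{k_m}(a)$ whenever $0\le k_i\le Cd^{2n-2}\log(2d)$, then it vanishes on the whole $\Z^m$-orbit of $a$.
\end{Cor}

We now describe the method. As in~\cite{bell,bgt,poonen}, an iterate of $f$ is the time-one map of a $p$-adic analytic flow $f^t$. The vector field of this flow is in general transcendental, and the degree of $f^k$ may grow exponentially. We can therefore neither differentiate $P$ along the flow nor use more than a bounded number of iterates.

Suppose that $P$ has $M$ zeros on some trajectory. As in Gabrielov's approach, we let the trajectory move. Among the nearby trajectories with at least $M$ zeros in the disc $|t|\le e^s$, we choose one on which $P$ is as large as possible. The logarithm $\Phi(s)$ of this maximum grows with slope at least $M$. The extremal trajectory is defined by transcendental conditions, but we show that finitely many iterates still detect it, with a loss of precision that is polynomial in $d$ and $M$. This forces $\Phi$ to stay close to a bounded number of graphs determined by Newton polygons. B\'ezout's theorem controls both the number and the slopes of these graphs, and the bound for $M$ follows.

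\subsection{Contents of the paper}

In \S\ref{sec:prelim} we collect the non-archimedean preliminaries. In \S\ref{sec:coord} we prove that the first iterates provide good coordinates at an extremal point. In \S\ref{sec:zeros} we bound the number of zeros on a $p$-adic trajectory, and in \S\ref{sec:orbits} we deduce the results stated above. Appendix~\ref{sec:app} contains a compactness statement used in \S\ref{sec:zeros}.

\section{General preliminaries}\label{sec:prelim}

\subsection{Valued fields and reductions}

Let $K$ be a complete algebraically closed extension of $\Q_p$, normalized by $|p|=1/p$. After enlarging $K$ we assume that $|K^*|=\R_{>0}$. For a positive integer $m$ we have $|m|\ge1/m$ and $|m!|\ge p^{-m}$.

The letters $L,\Omega$ denote complete algebraically closed extensions of $K$. The field \emph{generated} by some elements, written $L(w)$, is the smallest such field containing $L$ and these elements. A tilde denotes reduction. Vectors carry the maximum norm, $\B^n$ and $\D^n$ are the closed and open unit polydiscs, and $\|\cdot\|$ is the supremum norm. The notation $O(\tau)$ stands for a quantity of absolute value at most $\tau$.

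A tuple is \emph{generic over $L$} if its entries have absolute value $1$ and their residues are algebraically independent over $\tilde L$. In this case, the value at the tuple of any polynomial over $L$ has absolute value equal to its Gauss norm.

We use the following standard facts about a reduced $L$-affinoid $S$ of pure dimension $j$; see~\cite[Chapter 6]{bgr} and~\cite[Proposition 2.4.4]{berk}. The functions of norm at most $1$ define a formal model of $S$, topologically of finite type. Its special fiber $\tilde S$ is reduced and of pure dimension $j$, and it is connected if $S$ is. If functions of norm at most $1$ generate the affinoid algebra topologically, then their reductions define a finite map on $\tilde S$. The generic point of each component of $\tilde S$ is the reduction of a point of $S(\Omega)$ for some $\Omega$, and every function attains its norm at one of these points.

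\subsection{The flow}

In \S\S\ref{sec:prelim}--\ref{sec:zeros}, $f:\B^n\to\B^n$ is an analytic map over $K$ with
\begin{equation}\label{eq:near-id}
  \|f-\id\|\le p^{-10}.
\end{equation}
We recall Poonen's construction~\cite{poonen}. The operator $\Delta_fg=g\circ f-g$ has norm at most $p^{-10}$, and $|\binom tm|\le p^{9m}$ for $|t|\le p^8$. Hence
\begin{equation}
  f^t=\sum_{m\ge0}\tbinom tm\Delta_f^m(\id)
\end{equation}
is analytic in $(t,x)$ for $|t|\le p^8$, and $\|f^t-\id\|\le p^{-1}$. At non-negative integers it agrees with the iterates of $f$. It follows that $f^{t+t'}=f^t\circ f^{t'}$.

\begin{Lem}\label{lem:flow}
  Let $v=\partial_tf^t(0)|_{t=0}$. If $v=0$, then $f^t(0)$ is constant. If $|c|=r\le p^6$ and $|x|\le r|v|$, then every coefficient of $f^{cu}(x)-x-cuv$, as a series in $u$, is $O(r|v|/2)$.
\end{Lem}
\begin{proof}
  Write $f^t(x)=x+\sum_{m\ge1}t^mW_m(x)$, so that $\|W_m\|\le p^{-8m}$. Then $|W_m(x)-W_m(0)|r^m\le4^{-m}r|v|$. The group law gives $\partial_tf^t(0)=(d_0f^t)v$, that is, $(m+1)W_{m+1}(0)=(d_0W_m)v$. Thus $|W_{m+1}(0)|r^{m+1}\le(m+1)4^{-m}r|v|$ for $m\ge1$. Both assertions follow.
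\end{proof}

\subsection{Generic polydiscs}

The next lemma describes the standard higher-dimensional form of Dwork's generic disc.

\begin{Lem}\label{lem:disc}
  Let $S$ be a reduced $L$-affinoid of pure dimension $j$, let $w\in S(\Omega)$, and let $g$ be a $j$-tuple of functions on $S$ such that $g(w)$ is generic over $L$. There are a rational subdomain $U\subset S$ containing $w$ and a $j$-tuple $\zeta$ of functions on $U$, both defined over $L$, such that $z=\zeta-\zeta(w)$ identifies the residue class $\mathcal O\subset U_\Omega$ of $w$ with $\D^j$. Moreover:
  \begin{enumerate}
  \item Every function on $U$ defined over $L$ has constant absolute value on $\mathcal O$, equal to its norm. Its derivatives with respect to $z$ are functions of the same kind. The same holds for $U\times\B^1$ and $\mathcal O\times(u_0+\D^1)$, if $u_0$ is generic over $L(w)$.
  \item There is an $m$ such that $|g(z)-g(0)|\ge|z|^m$ whenever $|z|$ is close enough to $1$.
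  \end{enumerate}
\end{Lem}
\begin{proof}
  The point $w$ reduces to the generic point of a component of the reduction of $\{|g|\le1\}$. Choose a principal open subset of this reduction which contains that point, is smooth and irreducible, and has \'etale coordinates. Let $U$ be its preimage, and let $\zeta$ lift the coordinates. Then $\zeta$ is \'etale on the formal model, and Hensel's lemma identifies $\mathcal O$ with $\D^j$.

  A function of norm $1$ has non-zero reduction at the generic point. This proves (1), for $U\times\B^1$ as well as for $U$. The map $\tilde g$ is quasi-finite at $\tilde w$. Hence the reductions of $g-g(w)$ generate an ideal of $\tilde\Omega[[z]]$ containing $z_1^m,\ldots,z_j^m$ for some $m$. Lifting these relations up to order $m$ gives
  \[
    |z|^m\le\max\bigl(|g(z)-g(0)|,\ \kappa,\ |z|^{m+1}\bigr)
  \]
  for some $\kappa<1$, which proves (2).
\end{proof}

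\subsection{Perturbed linear sections}

Only the logarithm of the following bound will affect our estimates, so a crude argument suffices.

\begin{Lem}\label{lem:bezout}
  Let $Y\subset\A^n$ be a variety over $L$ of dimension at most $n-j$, the degrees of whose components sum to at most $D$. Let $w\in\B^n(L)$, and let $\phi:\B^n\to\B^n$ be analytic with $\|\phi-\id\|<1$. Let $\ell_1,\ldots,\ell_n$ be linear forms whose coefficients are generic over $L$. Then at most $D^j$ points $x\in Y\cap\B^n$ satisfy
  \begin{equation}\label{eq:section}
    \ell_i(\phi(x))=\ell_i(w),\qquad i=j+1,\ldots,n.
  \end{equation}
\end{Lem}
\begin{proof}
  Use the coordinates $X_i=\ell_i(x-w)$. For each $m\le j$ there is a polynomial $G_m(X_m,X_{j+1},\ldots,X_n)$ of degree at most $D$ and norm $1$ which vanishes on $Y$. We claim that $G_m$ can be chosen with $\tilde G_m(X_m,0,\ldots,0)\not\equiv0$. This certainly holds after a generic linear change of these $n-j+1$ forms. The new forms are again generic over $L$, and any two generic tuples generate isomorphic valued fields. The claim therefore holds for the original forms.

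  The ideal generated by the $G_m$ and the equations~\eqref{eq:section} now contains functions $X_i+O(\kappa)$ for $i>j$ and $g_m(X_m)+O(\kappa)$ for $m\le j$. Here $\kappa<1$, and $g_m$ is monic of norm $1$ and degree at most $D$. By repeated division with remainder, the quotient of the Tate algebra by this ideal is spanned by at most $D^j$ monomials.
\end{proof}

\section{Coordinates from the first iterates}\label{sec:coord}

Suppose that the Taylor coefficients of a tuple of functions along the flow separate all directions at some point. We show in this section that the values at the first $n$ integer times already do so, with a controlled loss.

Let $F$ be a tuple of analytic functions on $\B^n$, defined over $K$. Assume that the Zariski closure $\cX$ of the image of
\begin{equation}
  (x,\ F,\ F\circ f,\ \ldots,\ F\circ f^{n-1})
\end{equation}
has dimension $n$ and degree at most $D$. Fix $c\in K$ with $r=|c|\in[p^5,p^6]$, and write
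\begin{equation}
  F(f^{cu}(x))=\sum_{i\ge0}F_i(x)u^i .
\end{equation}

\begin{Thm}\label{thm:coord}
  Let $w\in\B^n(\Omega)$ and $M\ge1$, and assume that:
  \begin{enumerate}
  \item $|F_i(w)|\le1$ for all $i$, and $|F_i(w)|<1$ for $i>M$;
  \item the residues of the components of the $F_i(w)$ have transcendence degree $n$ over $\tilde K$.
  \end{enumerate}
  Let $u_0$ be generic over $K(w)$, and put $\xi=f^{cu_0}(w)$. Then among the components of $F,\ldots,F\circ f^{n-1}$ there are $y_1,\ldots,y_n$ with $dy_1\wedge\cdots\wedge dy_n\ne0$ such that
  \begin{equation}\label{eq:tame}
    \Bigl|\frac{\partial g}{\partial y_i}(\xi)\Bigr|\le\Lambda\,|g(\xi)|,
    \qquad \Lambda=(32r^2M^2D^n)^{7^n},
  \end{equation}
  for all $i$ and every meromorphic function $g$ on $\B^n$ defined over $K$.
\end{Thm}

By Lemma~\ref{lem:disc} applied to $\B^{n+1}$, no non-zero analytic function over $K$ vanishes at $(w,u_0)$. The same is therefore true at $\xi$, so~\eqref{eq:tame} is meaningful.

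The difficulty in the proof is that a $p$-adic function with a tiny derivative, such as $z^{p^m}$, need not be nearly constant. In the time direction this phenomenon will be controlled by $M$, and in the space directions by $D$. A similar polynomial loss on generic discs appears in the bounds of Dwork and Robba~\cite{dr} for linear differential equations.

\subsection{Induction on generic slices}

Choose linear forms $\ell=(\ell_1,\ldots,\ell_n)$ with coefficients generic over $K(w,u_0)$, and enlarge $\Omega$ to contain all these elements. Put
\[
  L_j=K(\ell,\ell_{j+1}(w),\ldots,\ell_n(w)),\qquad
  S_j=\{x\in\B^n:\ell_i(x)=\ell_i(w)\text{ for } i>j\}.
\]
Then $S_j$ is a closed polydisc of dimension $j$ over $L_j$. The field $\tilde L_j$ has transcendence degree at most $n-j$ over $\tilde L_n$. Hence some $j$ components of $F_0(w),\ldots,F_M(w)$ are generic over $L_j$. Lemma~\ref{lem:disc} gives an open polydisc $\mathcal O_j\subset S_j$ centered at $w$.

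These polydiscs are nested. Indeed, functions over $L_j$ have constant absolute value on $\mathcal O_{j-1}$, so $\mathcal O_{j-1}$ lies in the rational domain used to define $\mathcal O_j$. It lies in a single residue class, because a function bounded by $1$ on an open polydisc has constant residue.

For a function $g$ on $\B^n$ over $K$, and $z$ the coordinate on $\mathcal O_j$, we write
\begin{equation}
  g(z,u)=g\bigl(f^{c(u_0+u)}(z)\bigr),\qquad (z,u)\in\D^j\times\D^1 .
\end{equation}
With $h=1/c$ we have $(g\circ f)(z,u)=g(z,u+h)$. By Lemma~\ref{lem:disc}, all such functions, and all minors of their Jacobian matrices with respect to $z$, have constant absolute value on $\D^j\times\D^1$. In particular the components of $F\circ f^k$ are bounded by $1$ there. Also, every point $f^{c(u_0+u)}(z)$ maps to a point of $\cX$ which is Zariski generic over $K$.

Put $B=32r^2M^2D^n$. We shall prove the following by induction on $j$.

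\begin{Prop}\label{prop:ind}
  For $j=0,\ldots,n$ there are $j$ components of $F,\ldots,F\circ f^{j-1}$ whose Jacobian on $\mathcal O_j$ has absolute value at least $B^{-(7^j-1)/6}$.
\end{Prop}

The case $j=n$ implies Theorem~\ref{thm:coord}. Indeed, $|g(z,0)|$ is constant, so $|\partial g/\partial z|\le|g(\xi)|$ by the Cauchy estimate. The inverse of the Jacobian matrix has norm at most $\Lambda$, and the chain rule gives~\eqref{eq:tame}.

The case $j=0$ is empty. Let $j\ge1$, and let $y=(y_1,\ldots,y_{j-1})$ be given by the induction hypothesis. Since $\mathcal O_{j-1}\subset\mathcal O_j$, the Cauchy--Binet formula allows us to order the coordinates $z=(z',z_j)$ on $\mathcal O_j$ so that
\[
  J=\partial y/\partial z',\qquad \mu:=|\det J|\ge B^{-(7^{j-1}-1)/6}.
\]
Note that $\mu\le1$ and $|J^{-1}|\le1/\mu$. For $j=1$ the tuple $y$ is empty and $\mu=1$. Set
\begin{equation}\label{eq:param}
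  \eta=\frac{\mu^2}{4rM},\qquad \e'=\frac{\eta^2\mu}{2},\qquad \e=\frac{\e'\mu}{D^n},
\end{equation}
so that $\e\mu=\mu^7/B$. Let $\Psi$ be the set of components of $F$ and of $y\circ f$. The induction step is complete unless
\begin{equation}\label{eq:degenerate}
  \bigl|\det\partial(y,\psi)/\partial z\bigr|\le\e\mu\qquad\text{for all }\psi\in\Psi .
\end{equation}
In the rest of this section we assume~\eqref{eq:degenerate} and derive a contradiction.

\subsection{Variation along the fibers}

By Lemma~\ref{lem:disc}(2) we can fix $\sigma\in(1/2,1)$ such that
\begin{equation}\label{eq:sigma}
  \max_{i\le M}|F_i(z)-F_i(0)|>\max\Bigl(\tfrac12,\ \max_{i>M}|F_i(w)|\Bigr)
  \qquad\text{for }|z|=\sigma .
\end{equation}
Call $u\in\D^1$ \emph{admissible} if it belongs to $K$, or if it is the product of an element of $K$ and an element generic over $\Omega$. For such $u$, let $\Gamma_u$ be the connected component through $0$ of
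\[
  \{z:\ |z|\le\sigma,\ y(z,u)=y(0,u)\}.
\]
This is a smooth affinoid curve over $\Omega(u)$.

\begin{Lem}\label{lem:osc}
  If $u$ is admissible and $\psi\in\Psi$, then $|\psi(z,u)-\psi(0,u)|\le D^n\e$ on $\Gamma_u$.
\end{Lem}
\begin{proof}
  Let $\alpha\in K$ have absolute value equal to the norm of $\psi(\cdot,u)-\psi(0,u)$ on $\Gamma_u$. We may assume that $\alpha\ne0$. The function $g=(\psi(\cdot,u)-\psi(0,u))/\alpha$ has norm $1$ and has a zero. Since $\tilde\Gamma_u$ is connected, $\tilde g$ is non-constant on some component. Hence there is a point $z^1$ such that $g(z^1)$ is generic over $\Omega(u)$.

  Lemma~\ref{lem:disc} provides an open disc in $\Gamma_u$ centered at $z^1$, with coordinate $s$. By part (2) of that lemma, the series $g(s)-g(0)$ has a coefficient of absolute value $1$. Let $m$ be the first index of such a coefficient. Then the series has exactly $m$ zeros in the disc. The derivative $g'$ has constant absolute value, which is at least $|m|\ge1/m$. In particular the zeros are simple.

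  Along the fiber of $y$ we have
  \[
    d\psi=\pm\frac{\det\partial(y,\psi)/\partial z}{\det J}\,dz_j,
  \]
  and $|dz_j/ds|\le1$. By~\eqref{eq:degenerate} it follows that $|\alpha g'|\le\e$, and so $|\alpha|\le m\e$.

  It remains to show that $m\le D^n$. Put $t=c(u_0+u)$. The map $f^t$ sends the $m$ zeros to distinct solutions of
  \begin{equation}\label{eq:fiber}
    y(x)=y(f^t(w)),\qquad \psi(x)=\psi(f^t(w))+\alpha g(z^1),
  \end{equation}
  at which $d(y,\psi)$ has rank $j$. These equations define a linear section of $\cX$ over $L=K(w,u_0,u,g(z^1))$. Our points are Zariski generic in $\cX$ over $K$, so near them $\cX$ is smooth and coincides with the image of $\B^n$. They therefore lie on components of the section which have dimension exactly $n-j$.

  Let $Y\subset\A^n$ be the closure of the projection of the union of all such components. Its degree is at most $D$. The forms $\ell$ are generic over $L$, and our points satisfy~\eqref{eq:section} with $\phi=f^{-t}$. Lemma~\ref{lem:bezout} now gives $m\le D^j$.
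\end{proof}

On the other hand, the trajectories through $\Gamma_0$ must eventually separate. There is a point $z^*\in\Gamma_0(\Omega)$ with $|z^*|=\sigma$, for otherwise $\tilde\Gamma_0$ would be finite over a point. We have
\[
  F(z^*,u)-F(0,u)=\sum_i\bigl(F_i(z^*)-F_i(0)\bigr)(u_0+u)^i .
\]
Take the largest $i$ for which $|F_i(z^*)-F_i(0)|$ is maximal. By~\eqref{eq:sigma} we have $i\le M$, and the coefficient of $u^i$ in this series has absolute value at least $1/2$. Writing $\|\cdot\|_\rho$ for the norm on $|u|\le\rho$, we obtain
\begin{equation}\label{eq:separate}
  \|F(z^*,\cdot)-F(0,\cdot)\|_\rho\ge\tfrac12\rho^M,\qquad 0<\rho<1 .
\end{equation}

\subsection{Propagation in time}

We now use a Gronwall type argument to show that the trajectories through $\Gamma_0$ cannot separate. For $z\in\Gamma_0$ put
\begin{equation}
  G(z,u)=J(z,u)^{-1}\bigl(y(z,u)-y(0,u)\bigr)=\sum_{m\ge1}G_m(z)u^m .
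\end{equation}
Then $\|G_m\|\le1/\mu$, and $\|G\|_\rho=\max_m\|G_m\|\rho^m$. Let $\Delta G(z,u)=G(z,u+h)-G(z,u)$.

\begin{Lem}\label{lem:step}
  Let $u$ be admissible, and suppose that $|G(\cdot,u)|\le\tau\le\eta$ on $\Gamma_0$. Then on $\Gamma_0$ we have
  \[
    |\Delta G(z,u)|\le\max(\tau^2/\mu^2,\e'),\qquad |F(z,u)-F(0,u)|\le\eta .
  \]
\end{Lem}
\begin{proof}
  Since $\tau<\mu$, Hensel's lemma gives an analytic function $e$ on $\Gamma_0$ such that
  \[
    y(z'+e,z_j,u)=y(0,u),\qquad e=-G(z,u)+O(\tau^2/\mu),\qquad e(0)=0 .
  \]
  The curve $\Gamma_0$ remains connected over $\Omega(u)$, so $z\mapsto(z'+e,z_j)$ maps it into $\Gamma_u$. For $\psi\in\Psi$, Lemma~\ref{lem:osc} and Taylor's formula now give
  \[
    \psi(z,u)-\psi(0,u)=\frac{\partial\psi}{\partial z'}(z,u)\,G(z,u)+O\bigl(\max(\tau^2/\mu,D^n\e)\bigr).
  \]
  Applied to the components of $F$, this is the second assertion. Applied to $y\circ f$, it reads
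  \[
    J(z,u+h)G(z,u+h)=J(z,u+h)G(z,u)+O\bigl(\max(\tau^2/\mu,D^n\e)\bigr).
  \]
  Multiplying by $J(z,u+h)^{-1}$ gives the first assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ind}]
  We first bound $G$ on a small disc. We have $G(z,0)=0$ and $\e'\le\eta\le\mu^2$. Lemma~\ref{lem:step} therefore gives, by induction, $|G(z,kh)|\le\e'$ for all integers $k\ge0$. Consider the Newton series
  \[
    G(z,u)=\sum_{k\ge0}\frac{\Delta^kG(z,0)}{k!\,h^k}\prod_{i<k}(u-ih).
  \]
  Its coefficients are divided differences, so they are bounded by $1/\mu$. By what we have just proved, they are also bounded by $\e'(pr)^k$. For $\rho_1=p^2/r\le p^{-3}$ we conclude that
  \[
    \|G\|_{\rho_1}\le\max_k\min\bigl(p^{-3k}/\mu,\ \e'p^{3k}\bigr)\le\sqrt{\e'/\mu}<\eta .
  \]

  Next, let $\rho<1$ be any radius with $\|G\|_\rho\le\eta$. Apply Lemma~\ref{lem:step} at a generic point of the circle $|u|=\rho$, and use~\eqref{eq:separate}. We obtain
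  \begin{equation}\label{eq:two}
    \|\Delta G\|_\rho\le\frac{\eta^2}{\mu^2}=\frac{\eta}{4rM},\qquad \rho^M\le2\eta .
  \end{equation}
  The second inequality fails for $\rho$ close to $1$. For $j=1$, where $G$ is empty, this is already a contradiction. Otherwise it shows that there is a $\rho\in(\rho_1,1)$ with $\|G\|_\rho=\eta$. Choose $m\ge1$ with $\|G_m\|\rho^m=\eta$. Then
  \[
    \rho^m\ge\eta\mu\ge4\eta^2\ge\rho^{2M},
  \]
  and so $m\le2M$.

  Finally, we have $\Delta=\sum_{k\ge0}\frac{(h\partial_u)^k}{(k+1)!}\,h\partial_u$. Since $|h|/\rho\le p^{-2}$, the operator $(h\partial_u)^k/(k+1)!$ has norm at most $(k+1)p^{-2k}<1$ for $k\ge1$. Consequently
  \[
    \|\Delta G\|_\rho=|h|\,\|\partial_uG\|_\rho\ge\frac{|m|\,\eta}{r}\ge\frac{\eta}{2rM},
  \]
  which contradicts~\eqref{eq:two}. Thus~\eqref{eq:degenerate} is impossible. This proves the proposition, and with it Theorem~\ref{thm:coord}.
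\end{proof}

\section{An estimate for the number of zeros on a trajectory}\label{sec:zeros}

Let $n\ge2$, and let $f$ satisfy~\eqref{eq:near-id}. Let $\theta$ be a tuple of analytic functions on $\B^n$ which includes the coordinates. Assume that the Zariski closure of the image of
\begin{equation}\label{eq:theta}
  (\theta,\ \theta\circ f,\ \ldots,\ \theta\circ f^n)
\end{equation}
has dimension $n$ and degree at most $D$.

\begin{Thm}\label{thm:local}
  Let $P$ be a polynomial of degree at most $d$ in $\theta$, where $d\ge1$, and let $a\in\B^n(K)$. If the function $t\mapsto P(f^t(a))$ is not identically zero, then it has at most
  \begin{equation}
    C_n\,D^2d^{2n-2}\log(2Dd)
  \end{equation}
  zeros in the disc $|t|\le1$, counted with multiplicities.
\end{Thm}

We may assume that $a=0$. We may also assume that the vector $v$ of Lemma~\ref{lem:flow} is non-zero, and order the coordinates so that $|v_1|=|v|$.

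\subsection{Extremal trajectories}

Write $P(f^t(x))=\sum_iP_i(x)t^i$. For $r\in[p^5,p^6]$ and a point $x$ over any extension of $K$, put
\[
  \|P\|_{x,r}=\max_i|P_i(x)|r^i .
\]
Let $\nu(x,r)$ be the largest index attaining this maximum, with $\nu(x,r)=0$ if the series vanishes. For a non-zero series, $\nu(x,r)$ is the number of zeros in $|t|\le r$. Define
\begin{equation}
  M(r)=\sup\{\nu(x,r):\ |x|\le r|v|\}.
\end{equation}
This function is non-decreasing, and by Lemma~\ref{lem:finite} it is bounded. It suffices to estimate $M(p^5)$, which we may assume to be positive.

Fix $r_1<r_2$ in $[p^5,p^6]$. For $r=e^s\in[r_1,r_2]$ define
\begin{equation}
  \Phi(s)=\sup\bigl\{\log\|P\|_{x,r}:\ |x|\le r|v|,\ \nu(x,r)\ge M(r_1)\bigr\}.
\end{equation}
A point that competes in this supremum at $s$ also competes at every $s'>s$, and for such a point $\log\|P\|_{x,r}$ grows with slope at least $M(r_1)$. Hence
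\begin{equation}\label{eq:steep}
  \Phi(s')-\Phi(s)\ge M(r_1)(s'-s)\qquad\text{for }s'>s .
\end{equation}

\begin{Lem}\label{lem:extremal}
  Let $c\in K$ with $|c|=r=e^s\in[r_1,r_2]$. There are a point $w$ with $|w|\le r|v|$ and an index $m$ such that
  \[
    \|P\|_{w,r}=|P_m(w)|r^m=e^{\Phi(s)},
  \]
  and such that the residues of
  \begin{equation}\label{eq:generators}
    \frac{x_k}{cv_1}\quad(k=1,\ldots,n),\qquad \frac{c^iP_i}{c^mP_m}\quad(i\ge0)
  \end{equation}
  at $w$ have transcendence degree $n$ over $\tilde K$.
\end{Lem}
\begin{proof}
  Choose $b_0\in K$ with $|b_0|=e^{\Phi(s)-1}$. For $M(r_1)\le m\le M(r)$, let $U_m$ be the set defined by
  \[
    |x|\le r|v|,\qquad |b_0|\le|c^mP_m|,\qquad |c^iP_i|\le|c^mP_m|\ \text{ for all }i .
  \]
  Since $c^iP_i\to0$, only finitely many of these conditions matter, and $U_m$ is a rational domain. All its points compete in the definition of $\Phi(s)$. Conversely, every competitor close to the supremum lies in some $U_m$. Hence for some $m$, the norm of $c^mP_m$ on $U_m$ equals $e^{\Phi(s)}$.

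  This norm is attained at a point $w$ which reduces to the generic point of a component of $\tilde U_m$. The algebra of $U_m$ is topologically generated by the functions~\eqref{eq:generators} together with $b_0/(c^mP_m)$. Their residues at $w$ therefore have transcendence degree $n$. The last of these functions has residue zero at $w$, so it can be omitted.
\end{proof}

\subsection{An algebraic constraint on the extremal values}

Put $N=Dd^{n-1}$.

\begin{Prop}\label{prop:graphs}
  There are at most $C_nN$ functions $\beta:\R\to\R$, each Lipschitz with constant $Dd^n$, with the following property. For every $s\in[\log r_1,\log r_2]$, one of these functions satisfies
  \begin{equation}
    |\Phi(s)-\beta(s)|\le E:=C_nN\log\bigl(pDd\,M(r_2)\bigr).
  \end{equation}
\end{Prop}
\begin{proof}
  Fix $s$, take $c$ and $w$ as in Lemma~\ref{lem:extremal}, and choose $b\in K$ with $|b|=e^{\Phi(s)}$.

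  \emph{Step 1: choice of coordinates.} Extend $f$ to $\B^{n+1}$ by letting it fix the new coordinate $x_{n+1}$. Extend $w$ by a coordinate that is generic over $K(w)$, and put
  \[
    F=\Bigl(\frac{x_1}{cv_1},\ldots,\frac{x_n}{cv_1},\ \frac{x_{n+1}P}{b}\Bigr).
  \]
  We apply Theorem~\ref{thm:coord} in dimension $n+1$, with $M=M(r_2)$ and with $D(d+1)^{n+1}$ in place of $D$. Assumption (1) follows from Lemma~\ref{lem:flow} and the definition of $M(r_2)$. The field generated by the residues in assumption (2) contains the residues of~\eqref{eq:generators}. It also contains the residue of $x_{n+1}c^mP_m/b$, which is transcendental over them. So (2) holds as well.

  We obtain a point $\xi$ and functions $y_1,\ldots,y_{n+1}$ satisfying~\eqref{eq:tame}, with $|y_i(\xi)|\le1$. For a suitable $C_n$ we have $N\log(p\Lambda)\le E$.

  We can arrange that $y_1$ is the function $y_0=x_1/(cv_1)$. By Lemma~\ref{lem:flow}, the series $y_0(f^{cu}(w))$ reduces to a constant plus $u$. Hence $y_0(\xi)$ is generic over $K$, and the $u$-derivative of this series at $u_0$ has absolute value $1$. The corresponding derivatives of the $y_i$ have absolute value at most $1$. By the chain rule, the largest at $\xi$ of the functions $\lambda_i=\partial y_0/\partial y_i$, say $\lambda_1$, has absolute value at least $1$. When we replace $y_1$ by $y_0$, the dual derivations become $\lambda_1^{-1}\partial_1$ and $\partial_i-\lambda_i\lambda_1^{-1}\partial_1$. These still satisfy~\eqref{eq:tame}.

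  \emph{Step 2: the point $y(\xi)$ is nearly generic.} Let $T$ be a polynomial over $K$ in $n+1$ variables, of degree at most $N$ in the last $n$ of them. We claim that
  \begin{equation}\label{eq:near-generic}
    e^{-E}\|T\|\le|T(y(\xi))|\le\|T\| .
  \end{equation}
  The upper bound is clear. Since $y_1(\xi)$ is generic, the polynomial $T(y_1(\xi),\cdot)$ has norm $\|T\|$. This norm is the largest absolute value of its Taylor coefficients at $(y_2(\xi),\ldots,y_{n+1}(\xi))$. By~\eqref{eq:tame}, each of these coefficients has absolute value at most $(p\Lambda)^N|T(y(\xi))|$. This proves the claim.

  \emph{Step 3: the algebraic relation.} Each $y_i$ is of one of two types:
  \[
    y_i=\frac{Q_i}{cv_1}\ \text{ with }Q_i=x_k\circ f^j,\qquad\text{or}\qquad
    y_i=\frac{x_{n+1}Q_i}{b}\ \text{ with }Q_i=P\circ f^j .
  \]
  Here $j\le n$ and $Q_1=x_1$. As $s$ varies, the tuple $Q$ ranges over a set of at most $C_n$ possibilities.

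  The $Q_i$ are polynomials of degree at most $d$ on the $n$-dimensional variety defined by~\eqref{eq:theta}. Since the $y_i$ are algebraically independent, $Q$ has transcendence degree exactly $n$. Let $H(Q)=0$ be the irreducible relation. B\'ezout's theorem gives $\deg H\le Dd^n$. Applied to a general hyperplane section $x_1=\operatorname{const}$, it shows that $H$ has degree at most $N$ in its last $n$ variables.

  Write $H=\sum_kH_k$, where $H_k\ne0$ is homogeneous of degree $k$ in the variables of the second type. Let $H_k^c$ be obtained from $H_k$ by multiplying the variables of the first type by $cv_1$. Then
  \begin{equation}\label{eq:relation}
    \sum_k(b/x_{n+1})^kH_k^c(y)=0 .
  \end{equation}
  The function $\gamma_k(s)=\log\|H_k^c\|$ is a maximum of affine functions of $s$ with slopes in $[0,Dd^n]$.

  At $\xi$ we have $|x_{n+1}|=1$, and at least two terms of~\eqref{eq:relation} have maximal absolute value. By~\eqref{eq:near-generic}, for two different values of $k$ the number $\gamma_k(s)+k\Phi(s)$ is within $E$ of the maximum over all $k$. It follows that the convex function
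  \[
    \tau\mapsto\max_k\bigl(\gamma_k(s)+k\tau\bigr)
  \]
  has a corner within distance $E$ of $\Phi(s)$. Indeed, otherwise a single term would dominate on a larger interval around $\Phi(s)$, and would exceed all the others at $\Phi(s)$ by more than $E$. The corners are the numbers
  \[
    \beta_i(s)=\max_{k<i}\ \min_{l\ge i}\ \frac{\gamma_k(s)-\gamma_l(s)}{l-k},
  \]
  where $i$ runs over the integers for which both index sets are non-empty. For each $Q$ there are at most $N$ such functions, and each is Lipschitz with constant $Dd^n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

Suppose that $M(r_1)>Dd^n$. By~\eqref{eq:steep}, for each function $\beta$ of Proposition~\ref{prop:graphs} the set $\{s:|\Phi(s)-\beta(s)|\le E\}$ has diameter at most $2E/(M(r_1)-Dd^n)$. These sets cover $[\log r_1,\log r_2]$. Therefore, in all cases,
\begin{equation}
  M(r_1)\le Dd^n+\frac{C_nD^2d^{2n-2}\log\bigl(pDd\,M(r_2)\bigr)}{\log(r_2/r_1)} .
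\end{equation}

We remove $M(r_2)$ by the usual argument of Borel. Put $M_k=M(p^{6-2^{-k}})$ for $k\ge0$. For a suitable $A=C_nD^2d^{2n-2}\ge3$, the last inequality gives $M_k\le2^kA\log(AM_{k+1})$. The number $S=\sup_k4^{-k}M_k$ is finite and at least $1$, and
\[
  4^{-k}M_k\le2^{-k}A\log(4^{k+1}AS)\le A\log(4AS).
\]
Hence $S\le A\log(4AS)$. It follows that $S$ is at most an absolute constant times $A\log A$. Since $M(p^5)=M_0\le S$, the theorem is proved. \qed

\section{Zero estimates for orbits}\label{sec:orbits}

\subsection{Polynomial automorphisms}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
  The map $f$ permutes $(\Z/p^{20})^n$, so $a$ has a period $q_1\le p^{20n}$ modulo $p^{20}$. Modulo $p^{10}$, the differentials of $f^{q_1}$ at the points of the orbit are conjugate to each other. Their common order $q_2$ in $\operatorname{GL}_n(\Z/p^{10})$ is at most $p^{n+9}$. Put $q=q_1q_2$. For every point $a'$ of the orbit, the map
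  \begin{equation}\label{eq:rescale}
    x\mapsto p^{-10}\bigl(f^q(a'+p^{10}x)-a'\bigr)
  \end{equation}
  satisfies~\eqref{eq:near-id}. With $\theta=x$, the corresponding map~\eqref{eq:theta} is polynomial of degree at most $\delta^{nq}$. We may therefore apply Theorem~\ref{thm:local} with $D=\delta^{n^2q}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cube}]
  By Theorem~\ref{thm:uniform}, a polynomial which vanishes at $Cd^{2n-2}\log(2d)$ consecutive points of an $f_i$-orbit in $\Z_p^n$ vanishes on that whole orbit. Since the maps commute, this can be applied to $k_1,\ldots,k_m$ in turn.
\end{proof}

\subsection{\'Etale endomorphisms}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  The reduction to a polydisc follows~\cite{bgt}. We may discard finitely many points of the orbit, and we may split it into finitely many orbits of an iterate.

  The closures of the tails of the orbit stabilize, and $f$ permutes the components of the stable closure. By induction on the dimension, we may therefore assume that the orbit is dense in an irreducible variety $Y$ with $f(Y)\subset Y$. If $Y$ is a point there is nothing to prove. If $Y$ is a curve, the points of the orbit are distinct and B\'ezout's theorem applies. So we may assume that $\dim Y=n\ge2$.

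  The variety $Y$ is a component of $f^{-1}(Y)$, and normalization commutes with \'etale base change. Hence $f$ induces an \'etale endomorphism of the normalization of $Y$, which preserves its smooth locus $Y'$. Some point of the orbit lifts to $Y'$, and we start the orbit there.

  Choose a finitely generated ring over which $Y'$ has a smooth model, such that $f$ extends to an \'etale map of the model, and such that the point and the morphism $Y'\to\PP^N$ extend as well. By the embedding theorem of Lech and Cassels~\cite{cassels}, every finitely generated subring of $\C$ embeds in $\Z_p$ for some prime $p$. Extend such an embedding to an embedding of $\C$ into $K$.

  The orbit is eventually periodic modulo $p^{20}$. Let $a'$ be a point of its periodic part. Choose \'etale coordinates which vanish at $a'$ and are regular at its reduction. In these coordinates a suitable iterate $f^q$ is given by power series over $\Z_p$, with constant term $0$ modulo $p^{20}$ and invertible linear part. After replacing $q$ by a multiple, the linear part is the identity modulo $p^{10}$. Rescaling as in~\eqref{eq:rescale}, we obtain~\eqref{eq:near-id}.

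  Let $\theta$ consist of the rescaled coordinates and the affine coordinates of a standard chart of $\PP^N$ containing the reduction of $a'$. All components of~\eqref{eq:theta} are rational functions on $Y'$. The Zariski closure of its image therefore has dimension $n$, and its degree $D$ does not depend on $V$. The equation of $V$ is a polynomial of degree at most $d$ in $\theta$. Theorem~\ref{thm:local} now shows that the $f^q$-orbit of $a'$ either lies in $V$ or returns to $V$ at most $Cd^{2n-2}\log(2d)$ times. Finitely many such orbits cover a tail of the original one.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sub}]
  In degree $d$, the Hilbert function of $V$ is at most $\binom{d+m}{m}\deg V$ by~\cite{chardin}, while that of $Y$ is at least $\binom{d+n}{n}$. Hence $V$ lies on a hypersurface of degree at most $C_n(\deg V)^{1/(n-m)}$ which does not contain $Y$. Since $Y$ is irreducible and $f$ is dominant on it, every arithmetic progression of the orbit is dense in $Y$. So no progression occurs in Theorem~\ref{thm:main}, and the bound follows.
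\end{proof}

\subsection{Concluding remarks}\label{sec:remarks}

By analogy with~\cite{nes,bin}, one expects the bound $Cd^n$ in Theorem~\ref{thm:main}. We have not proved this. The slopes in Proposition~\ref{prop:graphs} do have the order $d^n$. The extra factor arises because there are about $d^{n-1}$ graphs, and $\Phi$ is known to follow them only within about $d^{n-1}\log d$. To reach the exponent $n$ by this method, one would have to show that $\Phi$ cannot gain height by passing repeatedly from one graph to the next.

Theorem~\ref{thm:local} uses $f$ only on one polydisc. The proof of Theorem~\ref{thm:main} therefore also applies to a Zariski dense orbit of a rational map, provided that in some smooth model over $\Z_p$ the reduced orbit stays in the locus where the map is defined and \'etale. Finally, our estimates concern the number of return times and give no bound for their size.

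\appendix

\section{A compactness property for the number of zeros}\label{sec:app}

The proof of Theorem~\ref{thm:local} starts from a non-effective bound, which is the $p$-adic form of Bautin's classical argument.

\begin{Lem}\label{lem:finite}
  The numbers $\nu(x,r)$ are bounded uniformly over all $r\in[p^5,p^6]$ and all points $x$ of $\B^n$.
\end{Lem}
\begin{proof}
  The functions $p^{-7i}P_i$ are bounded in the Tate algebra. This algebra is Noetherian and its ideals are closed~\cite[\S5.2]{bgr}. Let $P_0,\ldots,P_m$ generate the ideal spanned by all the $P_i$. By the open mapping theorem there is a constant $\kappa$ such that $p^{-7i}P_i=\sum_{k\le m}b_{ik}P_k$ with $\|b_{ik}\|\le\kappa$ for all $i$. Hence
  \[
    |P_i(x)|r^i\le\kappa p^{-i}\max_{k\le m}|P_k(x)|\le\kappa p^{-i}\|P\|_{x,r}.
  \]
  For a non-zero series, no index with $p^i>\kappa$ can therefore attain the maximum.
\end{proof}

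\begin{thebibliography}{99}

\bibitem{bell} J.~P. Bell, \emph{A generalised Skolem--Mahler--Lech theorem for affine varieties}, J. London Math. Soc. (2) \textbf{73} (2006), 367--379.

\bibitem{bgt} J.~P. Bell, D.~Ghioca and T.~J. Tucker, \emph{The dynamical Mordell--Lang problem for \'etale maps}, Amer. J. Math. \textbf{132} (2010), 1655--1675.

\bibitem{berk} V.~G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem{bin} G.~Binyamini, \emph{Multiplicity estimates: a Morse-theoretic approach}, Duke Math. J. \textbf{165} (2016), 95--128.

\bibitem{bin2} G.~Binyamini, \emph{Zero counting and invariant sets of differential equations}, Int. Math. Res. Not. (2019).

\bibitem{bs} G.~Binyamini and Y.~Salant, \emph{Sharp zero estimates for trajectories of polynomial vector fields}, arXiv:2609.24148.

\bibitem{bgr} S.~Bosch, U.~G\"untzer and R.~Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.

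\bibitem{cassels} J.~W.~S. Cassels, \emph{An embedding theorem for fields}, Bull. Austral. Math. Soc. \textbf{14} (1976), 193--198.

\bibitem{chardin} M.~Chardin, \emph{Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math. France \textbf{117} (1989), 305--318.

\bibitem{dr} B.~Dwork and P.~Robba, \emph{Effective $p$-adic bounds for solutions of homogeneous linear differential equations}, Trans. Amer. Math. Soc. \textbf{259} (1980), 559--577.

\bibitem{gab} A.~Gabrielov, \emph{Multiplicity of a zero of an analytic function on a trajectory of a vector field}, The Arnoldfest, Fields Inst. Commun. \textbf{24} (1999), 191--200.

\bibitem{nes} Yu.~V. Nesterenko, \emph{Estimates for the number of zeros of certain functions}, New advances in transcendence theory (Durham, 1986), Cambridge Univ. Press, 1988, 263--269.

\bibitem{ny} D.~Novikov and S.~Yakovenko, \emph{Trajectories of polynomial vector fields and ascending chains of polynomial ideals}, Ann. Inst. Fourier \textbf{49} (1999), 563--609.

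\bibitem{os} A.~Ostafe and M.~Sha, \emph{On the quantitative dynamical Mordell--Lang conjecture}, arXiv:1501.02543.

\bibitem{poonen} B.~Poonen, \emph{$p$-adic interpolation of iterates}, Bull. London Math. Soc. \textbf{46} (2014), 525--527.

\bibitem{robba} P.~Robba, \emph{Nombre de z\'eros des fonctions exponentielles-polyn\^omes}, Groupe d'\'etude d'analyse ultram\'etrique \textbf{4} (1976--77), expos\'e 9.

\bibitem{schmidt} W.~M. Schmidt, \emph{The zero multiplicity of linear recurrence sequences}, Acta Math. \textbf{182} (1999), 243--282.

\bibitem{xie} J.~Xie, \emph{Around the dynamical Mordell--Lang conjecture}, arXiv:2307.05885.

\end{thebibliography}

\end{document}
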